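\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{The ternary Goldbach problem with progressions and arithmetic weights in all three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Vinogradov's asymptotic formula \cite{Vin} for the prime solutions of
$p_1+p_2+p_3=N$ was extended by Zulauf \cite{Zul} to primes lying in progressions
with small moduli. Write $\LL=\log N$ and, for $(k_i,l_i)=1$, put
\[
\Delta_{{\bf k},{\bf l}}(N)=
\sum_{\substack{p_1+p_2+p_3=N\\ p_i\equiv l_i\,(k_i)}}\log p_1\log p_2\log p_3
-\frac{N^2\,\mathfrak S_{{\bf k},{\bf l}}(N)}{2\varphi(k_1)\varphi(k_2)\varphi(k_3)},
\]
where $\mathfrak S_{{\bf k},{\bf l}}(N)$ is the singular series given in \cite{Hal}.
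Tolev \cite{Tol-2} conjectured that the sum of
$\max_{\bf l}|\Delta_{{\bf k},{\bf l}}(N)|$ over $k_1,k_2,k_3\le\sqrt N\LL^{-B}$
is $O(N^2\LL^{-A})$, for any $A$ and a suitable $B=B(A)$.
Improving on Halupczok \cite{Hal}, he proved that
\begin{equation}\label{tolev}
\sum_{k_1,k_2\le\sqrt N\LL^{-B}}\ \max_{\substack{(l_1,k_1)=1\\(l_2,k_2)=1}}
\Bigg|\sum_{\substack{k_3\le N^{1/3}\LL^{-B}\\(k_3,l_3)=1}}
\lambda(k_3)\Delta_{{\bf k},{\bf l}}(N)\Bigg|\ll N^2\LL^{-A}
\end{equation}
when $l_3$ is fixed and $|\lambda(k)|\le1$.
The exponent $1/3$ comes from the minor arc estimate of \cite{Tol-1} for
$\sum_k\lambda(k)S_{k,l}(\alpha)$, where
\[
S_{k,l}(\alpha)=\sum_{p\le N,\ p\equiv l\,(k)}(\log p)\,e(\alpha p).
\]
For well-factorable $\lambda$ it was raised to $4/9$ by Mikawa \cite{Mik} and to
$1/2-\varepsilon$ by Matom\"aki \cite{Mat}. For arbitrary $\lambda$ the exponent
in the literature is $1/3$; see Shao and Ter\"av\"ainen \cite{ST}.

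\bigskip

This limitation has blocked a natural application. Let $r(n)$ be the number of
representations of $n$ as a sum of two squares and let $\tau(n)$ be the divisor function.
In \cite{Tol-3} Tolev obtained an asymptotic formula for the ternary problem with
a weight $r(p-1)$ on two of the primes, and noted that the method also applies to $\tau(p-1)$.
He posed the problem of attaching such weights to all three primes, observing that
\eqref{tolev} is too weak for it. Ter\"av\"ainen \cite{Ter} later showed by transference that
every large odd $N$ is a sum of three primes of the form $x^2+y^2+1$, but his method
gives no asymptotic formula.

\bigskip

Here we reach the exponent $1/2$ in all three moduli, and we solve the problem
of \cite{Tol-3} unconditionally. In the following statements $c>0$ is a small absolute constant.

\begin{theorem}\label{T1}
Fix a positive integer $l_3$ and $\varepsilon>0$. If $\frac12\le K_1,K_2,K_3\le N^{1/2-\varepsilon}$, then
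\[
\sum_{\substack{k_1\sim K_1\\k_2\sim K_2}}\ \max_{\substack{(l_1,k_1)=1\\(l_2,k_2)=1}}\
\sum_{\substack{k_3\sim K_3\\(k_3,l_3)=1}}\big|\Delta_{{\bf k},{\bf l}}(N)\big|\ll N^2\LL^{-c}.
\]
\end{theorem}

Thus $\Delta_{{\bf k},{\bf l}}(N)=o(N^2/k_1k_2k_3)$ for almost all triples of moduli up to
$N^{1/2-\varepsilon}$. This falls short of Tolev's full conjecture. The residue $l_3$ is fixed
and the maximum stands outside the last sum, as in \eqref{tolev}, and we save only a small
power of $\LL$ in each dyadic range.

\bigskip

Let $\chi$ be the non-principal character modulo $4$. Put $\psi=\chi$ if $h=r$, and $\psi=1$ if $h=\tau$.
Define a function $g_{h,p}$ on $\mathbb Z_p$, vanishing on $p\mathbb Z_p$, by
\[
g_{h,p}(x)=\frac{p-\psi(p)}{p-1}\sum_{u=0}^{v}\psi(p)^u
\qquad (p\nmid x,\ \ p^v\,\|\,x-1),
\]
with the exception that $g_{r,2}(x)=2+2\chi\big((x-1)/2^v\big)$ for odd $x$.

\begin{theorem}\label{T2}
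Let $h_1,h_2,h_3\in\{r,\tau\}$, and suppose that exactly $s$ of them equal $\tau$. Then
\[
\sum_{p_1+p_2+p_3=N}\ \prod_{i=1}^3h_i(p_i-1)\log p_i
=\frac{\pi^{3-s}}2\,\mathfrak S_{\bf h}(N)\,N^2\LL^{s}+O\big(N^2\LL^{s-c}\big).
\]
Here $\mathfrak S_{\bf h}(N)=\prod_p(g_{h_1,p}*g_{h_2,p}*g_{h_3,p})(N)$, the convolutions
being taken with respect to the Haar probability measure on $\mathbb Z_p$.
For odd $N$ we have $\mathfrak S_{\bf h}(N)\asymp1$.
\end{theorem}

Both results rest on a new treatment of the minor arcs. Let $\MM(P)$ be the set of
$\alpha\in\mathbb R/\mathbb Z$ with $\|q\alpha\|\le P/N$ for some $q\le P$, and let $\mm(P)$ be its complement.

\begin{theorem}\label{T3}
Fix a positive integer $l$ and $\varepsilon>0$. There is an absolute constant $B$ such that
\[
\sum_{k\sim K,\ (k,l)=1}|S_{k,l}(\alpha)|\ll N\LL^{-c}
\]
if $K\le N^{1/2-\varepsilon}$ and $\alpha\in\mm(\LL^B)$, and also if
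$K\le N^{1-\varepsilon}$ and $\alpha\in\mm(\exp\LL^{1/100})$.
\end{theorem}

The main step is the Proposition below. We extract small prime factors from $p-l$ in the manner of
Daboussi and Ramar\'e, and Cauchy's inequality leads to a determinant equation, which we regard
as a graph. This graph, its padding by auxiliary primes, and the use of primes of widely separated
sizes with a separation condition are taken from the work of OpenAI \cite{OAI-1,OAI-2} on shifted primes;
see also \cite{HLWW,JLL,Wal}. High traces of such graphs were used earlier by
Helfgott and Radziwi{\l}{\l} \cite{HR} and by Pilatte \cite{Pil}.
We use no result from these papers. Our cancellation comes from the character $e(\alpha n)$ itself.
Its product around a closed walk oscillates unless a certain sum of fractions is an integer,
and the walks for which this happens can be counted directly.

\bigskip

Throughout, $N$ is large and odd, $p$ denotes a prime, $e(\alpha)=e^{2\pi i\alpha}$,
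$\|\alpha\|$ is the distance to the nearest integer, and $k\sim K$ means $K<k\le2K$.
We write $\widehat f(\alpha)=\sum_nf(n)e(\alpha n)$. Norms of sequences refer to the counting measure.
The symbol $\LL^{-\infty}$ stands for a quantity which is $O(\LL^{-C})$ for every $C$.
The positive integer $l$ is fixed, and implied constants may depend on all fixed parameters. Put
\[
t=[\LL^{1/400}],\quad G=e^{t^3},\quad H=e^{t^4},\quad z=e^{\sqrt\LL},\quad
Z=\sqrt N\,H^{-1},\quad Q=\sqrt N\,H^{-3}.
\]
Let $\rho_w$ be the indicator function of the positive integers with no prime factor $\le w$, and let $\rho=\rho_Z$.

\bigskip

{\bf Some lemmas.}
If $\alpha\in\mm(P)$ and $P\le H$, then $|\alpha-a/q|\le q^{-2}$ for a reduced fraction with $P<q\le N/P$.
So \cite[Lemma 2.2]{Vau} and Cauchy's inequality give
\begin{equation}\label{min}
\sum_{s\le N/P}\tau(s)^2\min\Big(\frac Ns,\frac1{\|\alpha s\|}\Big)\ll N\LL^{9}P^{-1/2}.
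\end{equation}
Our sieve bounds come from the following special case of Henriot's theorem
\cite[Corollary 1 and the remark after it]{Hen}.

\begin{lemma}\label{L1}
Let $N^{\varepsilon}\ll x\le N$. Let $\ell_i$ be at most four pairwise non-proportional primitive linear
polynomials with integer coefficients $O(N)$. Suppose that $F_i\ge0$, $F_i(0)=0$ and
$F_i(mn)\le\tau(m)^2F_i(n)$ for $(m,n)=1$. Then
\[
\sum_{n\le x}\prod_iF_i(|\ell_i(n)|)\ll x\LL^{o(1)}\prod_i\bigg(\frac1\LL\sum_{n\le N}\frac{F_i(n)}n\bigg).
\]
\end{lemma}

We shall apply it, among others, to Hooley's function
\[
\mathcal H(n,\psi)=\sup_{0<y<y'\le2y}\Big|\sum_{k\mid n,\ y<k\le y'}\psi(k)\Big|\ge1
\]
and to its square. By \cite[Theorem 70]{HT} and \cite{BT}, the mean values of $\mathcal H(n,1)$ and of
$\mathcal H(n,\chi)^2$ over $n\le x$ are $(\log x)^{o(1)}$. Hence
\begin{equation}\label{hooley}
\sum_{n\le N}\frac{\mathcal H(n,1)+\mathcal H(n,\chi)^2}n\ll\LL^{1+o(1)}.
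\end{equation}

\begin{lemma}\label{L2}
Let $w\in\{Z,\sqrt N\}$ and $y\le N$. Up to a remainder supported on $[1,N]$ and of $\ell^2$ norm
$\sqrt N\LL^{-\infty}$, the function $\rho_w(\nu)1_{\nu\le y}$ is a linear combination (an integral),
of total weight $O(\LL^3)$, of functions of the two types
\[
{\rm(I)}\ \ f(\nu)=1_{\nu\le y}\sum_{m\mid\nu,\ m\le N^{1/10}}a_m,\qquad
{\rm(II)}\ \ f(\nu)=\sum_{\substack{mn=\nu\\ m\sim M,\ n\sim V}}a_mb_n .
\]
Here $|a_m|,|b_n|\le1$, the $b_n$ are supported on primes, $z\le V\le w$ and $N/G<MV\le N$.
\end{lemma}

{\bf Proof:} Let $P^-(m)$ be the least prime factor of $m$, with $P^-(1)=\infty$. By Buchstab's identity,
\[
\rho_w(\nu)=\rho_z(\nu)-\#\{(m,p):\ mp=\nu,\ z<p\le w,\ p\le P^-(m)\}.
\]
Write $\rho_z(\nu)$ as the sum of $\mu(m)$ over the divisors $m$ of $\nu$ composed of primes $\le z$.
By Rankin's trick, the sum of $1/m$ over such squarefree $m>N^{1/10}$ is $\LL^{-\infty}$.
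We put these $m$ into the remainder. We split the second term into dyadic boxes, and put those
with $MV\le N/G$ into the remainder too. The remainder is $O(\tau(\nu))$ and has $\ell^1$ norm
$N\LL^{-\infty}$, so H\"older's inequality bounds its $\ell^2$ norm.
In the other boxes we separate the condition $p\le s:=\min(P^-(m),[y/m])$ by
\[
1_{p\le s}=\int_0^1e(\theta(s-p))\sum_{0\le j\le N}e(-\theta j)\,d\theta ,
\]
which costs a factor $O(\LL)$. \hfill$\square$

\begin{lemma}\label{L3}
Let $A>0$, and let $B$ be large in terms of $A$. If $w\in\{Z,\sqrt N\}$, $y\le N$ and
$\alpha\in\MM(H)\setminus\MM(\LL^B)$, then
\[
\sum_{k\le4Q}\max_{(b,k)=1}\Big|\sum_{\nu\le y,\ \nu\equiv b\,(k)}\rho_w(\nu)e(\alpha\nu)\Big|\ll N\LL^{-A}.
\]
\end{lemma}

{\bf Proof:} Apply Lemma \ref{L2}. For any residues $b_k$, the function
$\sum_{k\le4Q}1_{\nu\equiv b_k\,(k)}$ has squared $\ell^2$ norm $O(N\LL^3)$ on $[1,N]$.
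This disposes of the remainder. Type (I) is covered by \eqref{min}.

Let $f$ be of type (II). Write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le H$ and $|\beta|\le H/N$.
Then $q(1+N|\beta|)>\LL^B$. We expand in characters modulo $k$ and pass to primitive characters
$\xi$ of conductor $s$, absorbing the condition $(mn,k/s)=1$ into the coefficients.
At the cost of a factor $\LL$, it suffices to bound
\[
\sum_{s\le4Q}\frac1{\varphi(s)}\max_{(b,s)=1}
\Big|\sideset{}{^*}\sum_{\xi\,(s)}\overline\xi(b)\sum_\nu f(\nu)\xi(\nu)e(\alpha\nu)\Big|
\]
for every $f$ of type (II).

For $s>H^3$, divide the range of $m$ into classes modulo $q$ and into $O(H)$ intervals
$(m_0,m_0+M/H]$, and expand $e(\beta(m-m_0)n)$ in its Taylor series.
This separates $m$ from $n$ at a cost $O(H^2)$. By the large sieve, these $s$ contribute
\[
\ll H^2\LL\big(NH^{-3}+\sqrt{N(M+V)}+Q\sqrt N\big)\ll N\LL H^{-1}.
\]

For $s\le H^3$ and $(\nu,s)=1$ we have
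$\sum^*_\xi\overline\xi(b)\xi(\nu)=\sum_{k\mid(s,\nu-b)}\varphi(k)\mu(s/k)$.
We absorb $(mn,s/k)=1$ as before. At a further cost $\LL^2$ we are left with
\[
\Sigma=\sum_{k\sim K}\max_{(b,k)=1}\Big|\sum_{\nu\equiv b\,(k)}f(\nu)e(\alpha\nu)\Big|,\qquad K\le H^3.
\]
Cauchy's inequality in $k$ and $m$ gives
\[
\Sigma^2\ll KMV\sum_{k\sim K}\ \sum_{0\le j\le V/K}\min\Big(\frac MK,\frac1{\|\alpha k^2j\|}\Big).
\]
Here $|\beta|k^2j<1/(2q)$. So the minimum is at most $2q$ if $q\nmid k^2j$. These terms, together
with those having $j=0$, contribute $N^2\LL^{-\infty}$. In the other terms $j$ is a multiple of
$q/(q,k^2)$, and the minimum is $\ll N(1+N|\beta|)^{-1}K^{-2}j^{-1}$.
Since $(q,k^2)\le\sqrt q\,(q,k)$, they contribute
\[
\ll\frac{N^2\LL\,\tau(q)}{\sqrt q\,(1+N|\beta|)}\ll N^2\LL^{1-B/3}.
\]
The lemma follows. \hfill$\square$

\bigskip

We come to the main estimate. Let $J\ge3$ be a fixed integer, put $\sigma=1/(24J)$, and define
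\[
I_i=\big(\exp t^{(2i-1)\sigma},\ \exp t^{2i\sigma}\big],\qquad 1\le i\le J.
\]

\begin{proposition}
Let $A>0$, and let $J$ be large in terms of $A$. Suppose that $|\gamma_d|\le1$ and that $\gamma_d$ is
supported on the products $d=p_1\cdots p_J$ with $p_i\in I_i$. Then for $\alpha\in\mm(H)$ and $y\le N$ we have
\[
\sum_{u\ge1}\tau(u)\Big|\sum_{du+l\le y}\gamma_d\,\rho(du+l)\,e(\alpha du)\Big|\ll N\LL^{-A}.
\]
\end{proposition}

{\bf Proof of the Proposition:}
Apply Lemma \ref{L2} with $w=Z$. By Cauchy's inequality the remainder contributes $N\LL^{-\infty}$.
Divide the range of $d$ into $O(t^{J/12})$ boxes $p_i\sim P_i$. In a given box,
let $\mathcal P_i$ be the set of all primes $p\sim P_i$, let $\mathcal D$ be the set of products
$p_1\cdots p_J$ with $p_i\in\mathcal P_i$, and put $D=P_1\cdots P_J$.
The choice of the intervals $I_i$ ensures that
\begin{equation}\label{lac}
P_1^{-1}=\LL^{-\infty},\qquad t^JP_1\cdots P_{i-1}\le P_i^{1/2},\qquad \log D\ll t^{1/12}.
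\end{equation}
We shall prove, for $f$ of either type, that
\begin{equation}\label{goal}
\Sigma:=\sum_{u\ge1}\Big|\sum_{d\in\mathcal D}\gamma_df(du+l)e(\alpha du)\Big|^2\ll DN\,t^{(2-J)/3}.
\end{equation}
Only $u\le4N/D$ occur. So \eqref{goal} and Cauchy's inequality bound the sum in the Proposition by
$O(N\LL^5t^{1/3-J/12})$, which suffices when $J$ is large.

Expand the square as a sum over $d,d^*$. If $f$ is of type (I), then $u$ runs over at most one class
modulo $[m,m']$, because $(dd^*,l)=1$. The terms with $d=d^*$ give $O(N\LL^3)$.
The others give $O(DN\LL^9H^{-1/2})$, by \eqref{min} with $s=[m,m']\,|d-d^*|$.

From now on $f$ is of type (II). Put $X=MV$. Since $V\le Z$ and $X>N/G$, we have $M/V\ge H$.
There are $O(D^2/P_1)$ pairs with $(d,d^*)>1$, and $f\ll\LL$, so these pairs contribute $DN\LL^{-\infty}$.
The coprime pairs contribute
\[
\Sigma'=\sum\gamma_d\overline{\gamma_{d^*}}\,a_mb_{n'}\overline{a_{m'}b_n}\,e\big(\alpha(mn'-m'n)\big),
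\]
where the sum is over coprime $d,d^*\in\mathcal D$, over $m,m'\sim M$ and over primes $n,n'\sim V$ with
\begin{equation}\label{det}
d^*(mn'-l)=d(m'n-l).
\end{equation}
This equation implies
\begin{equation}\label{cong}
d^*mn'\equiv l(d^*-d)\ (n),\qquad dm'n\equiv l(d-d^*)\ (n'),\qquad mn'\equiv l\ (d).
\end{equation}
As $V$ exceeds every fixed power of $D$, it follows that $n\nmid mn'$ and $n'\nmid m'n$.

\bigskip

{\it The graph.}
Let $\mathcal E$ be the set of products of $Jt$ distinct primes, $t$ from each $\mathcal P_i$.
Its elements are at most $E_{\max}=(2^JD)^t$.
A {\it vertex} is a triple $x=(m,n,E)$ with $m\sim M$, $n\sim V$ prime, $n\nmid m$ and $E\in\mathcal E$.
There are $O(X|\mathcal E|)$ vertices. A {\it label} for $E$ is a pair $(d,d^*)\in\mathcal D^2$
with $d^*\mid E$ and $(d,E)=1$. We draw an edge with this label from $x$ to $x'=(m',n',E')$
if $E'=Ed/d^*$ and \eqref{det} holds. Its weight is
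$\gamma_d\overline{\gamma_{d^*}}\,e(\alpha(mn'-m'n))$.
The reverse edge has the label $(d^*,d)$ and the conjugate weight.

Put $\phi(x)=a_m\overline{b_n}$, and sum the weights multiplied by $\phi(x)\overline{\phi(x')}$ over all edges.
With $\pi_i=|\mathcal P_i|$, the result is $\Sigma'$ multiplied by
\begin{equation}\label{mult}
\prod_i\binom{\pi_i-2}{t-1}=|\mathcal E|\prod_i\frac{t(\pi_i-t)}{\pi_i(\pi_i-1)}\gg\frac{|\mathcal E|\,t^J}D .
\end{equation}

Call $(m\bmod n,\,n,\,E)$ the {\it shadow} of $x$. For a given shadow and label, let $n'(d,d^*)$
be the unique solution $n'\in(V,V+n]$ of the first congruence in \eqref{cong}.
By the first two congruences there, the label of an edge and the shadow of its initial vertex
determine the shadow of its terminal vertex.

We say that a label $(d,d^*)$, where $d=p_1\cdots p_J$, is {\it exceptional} for a shadow if,
for some $i$, there is another label $(\tilde d,\tilde d^*)$ such that
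\[
p_i\cdots p_J\mid\tilde d,\qquad n'(\tilde d,\tilde d^*)\equiv n'(d,d^*)\ (p_i).
\]
Fix $n$, $E$, $i$ and both labels. The difference of the two values of $n'$ lies in $(-n,n)$.
Modulo $n$ it equals $l(d/d^*-\tilde d/\tilde d^*)/m$, and the coefficient of $1/m$ is
non-zero because $0<|d\tilde d^*-\tilde dd^*|<n$.
So the difference is divisible by $p_i$ for $O(V/P_i)$ classes $m$ modulo $n$.
There are at most $t^JP_1\cdots P_{i-1}$ choices of $(\tilde d,\tilde d^*)$.
By \eqref{lac}, a given label is therefore exceptional for $O(VP_1^{-1/2})$ classes $m$.
By the third congruence in \eqref{cong}, a shadow and a label belong to $O(M/(VD))$ edges.
Hence the number of edges with an exceptional label is
\[
\ll V|\mathcal E|\cdot t^JD\cdot VP_1^{-1/2}\cdot\frac M{VD}\ll X|\mathcal E|.
\]
We delete these edges and their reverses. Whether an edge is deleted depends only on its
initial shadow and its label. Let $\mathcal A$ be the Hermitian matrix of the remaining weights.
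In view of \eqref{mult}, it suffices for \eqref{goal} to show that
\begin{equation}\label{form}
|\langle\mathcal A\overline\phi,\overline\phi\rangle|\ll X|\mathcal E|\,t^{(2J+2)/3}.
\end{equation}

Put $R=t^2$ and $\zeta(x)=Em/n$. Along an edge, \eqref{det} gives
\begin{equation}\label{step}
\zeta(x)-\zeta(x')=\frac{l(E-E')}{nn'} .
\end{equation}
The fractions $m/n$ are reduced and at least $(2V)^{-2}$ apart.
So $O(RE_{\max}^2)$ vertices can be reached in $R$ steps from a given one, and this number is $O(e^R)$
by \eqref{lac}. Jensen's inequality for the spectral measure, followed by Cauchy's inequality, gives
\[
|\langle\mathcal A\overline\phi,\overline\phi\rangle|^{2R}
\le\|\phi\|_2^{4R-2}\,\|\mathcal A^R\overline\phi\|_2^2
\ll\|\phi\|_2^{4R-2}\,e^R\operatorname{tr}\mathcal A^{2R}.
\]
Thus \eqref{form} will follow once we show that, with $C=C(J)$,
\begin{equation}\label{trace}
\operatorname{tr}\mathcal A^{2R}\ll X|\mathcal E|\,\big(Ct^{(2J+2)/3}\big)^{2R}.
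\end{equation}

\bigskip

{\it Families of walks.}
Consider walks $x_j=(m_j,n_j,E_j)$, $0\le j\le s$, where $s\le2R$, with labels $(d_j,d_j^*)$.
Two walks belong to the same {\it family} if they have the same initial shadow and the same labels.
Then all their shadows agree. By \eqref{step}, their values $\zeta(x_j)$ differ by a number $T$
independent of $j$, so one walk is obtained from the other by
\begin{equation}\label{shift}
m_j\longmapsto m_j+Tn_j/E_j .
\end{equation}
Since $m_j\bmod n_j$ is unchanged, $T$ is an integer multiple of $\Pi=[E_0,\dots,E_s]$.
Conversely, every multiple $T$ of $\Pi$ gives a walk of the family as long as all $m_j\sim M$.
These conditions confine $T$ to an interval of length at most $ME_0/V$.
By \eqref{lac} we have $\Pi\le G\le M/V$. So a family has at most
\begin{equation}\label{size}
2\,\frac MV\cdot\frac{E_0}\Pi
\end{equation}
members.

The trace in \eqref{trace} is a sum over families of closed walks of length $2R$.
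The product of the weights around such a walk is $e(\alpha\Omega)$ times a factor of modulus at most $1$
which depends only on the labels. Here
\[
\Omega=\sum_{j<2R}(m_jn_{j+1}-m_{j+1}n_j),
\]
and the shift \eqref{shift} increases $\Omega$ by $T\omega$, where
\[
\omega=\sum_{j<2R}n_jn_{j+1}\Big(\frac1{E_j}-\frac1{E_{j+1}}\Big).
\]
So a family contributes $O(\min(M/V,\|\alpha\Pi\omega\|^{-1}))$. Define
\[
\delta_s=\sum_{j<s}\Big(\frac{d_j^*}{d_j}-\frac{d_j}{d_j^*}\Big),
\]
and call the family {\it degenerate} if $\delta_{2R}$ is an integer.

\bigskip

{\it Non-degenerate families.}
Put $w_j=E_jm_j$, $v_j=(w_j,n_j)$ and $c_{ij}=w_in_j-w_jn_i$. By \eqref{step},
\[
c_{j,j+1}=l(E_j-E_{j+1})\ne0,\qquad c_{ij}\ll RE_{\max}.
\]
We also have $c_{01}v_j=c_{j1}v_0+c_{0j}v_1$. Let $\lambda_j(\xi)=c_{j1}\xi_0+c_{0j}\xi_1$, and consider the
binary quadratic form
\[
F(\xi_0,\xi_1)=\Pi\sum_{j<2R}\lambda_j(\xi)\lambda_{j+1}(\xi)\Big(\frac1{E_j}-\frac1{E_{j+1}}\Big).
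\]
It has integer coefficients $O(G^2)$, and $F(n_0,n_1)=c_{01}^2\Pi\omega$.

We claim that $F$ does not vanish identically. If it did, so would its polar form.
Evaluating the latter at $(w_0,w_1)$ and $(n_0,n_1)$, we would get
\begin{align*}
0&=\sum_j(w_jn_{j+1}+w_{j+1}n_j)\Big(\frac1{E_j}-\frac1{E_{j+1}}\Big)\\
&=2\Omega-\sum_jc_{j,j+1}\Big(\frac1{E_j}+\frac1{E_{j+1}}\Big)=2\Omega-l\delta_{2R}.
\end{align*}
The denominator of $\delta_{2R}$ is prime to $l$, so the family would be degenerate. This proves the claim.

There are $G^{O(1)}$ possibilities for $E_0$, the labels and $F$.
Given $E_0$ and the labels, the pair $(n_0,n_1)$ determines the family, by \eqref{cong}.
Also $\|\alpha F(n_0,n_1)\|\le c_{01}^2\|\alpha\Pi\omega\|$.
Hence the non-degenerate families contribute
\begin{equation}\label{nondeg}
\ll G^{O(1)}\max_{F\ne0}\sum_{n_0,n_1\sim V}\min\Big(\frac MV,\frac1{\|\alpha F(n_0,n_1)\|}\Big),
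\end{equation}
where $n_0,n_1$ now run over all integers in their range.

One of $F(1,0)$, $F(0,1)$, $F(1,1)$ is a non-zero integer $b\ll G^2$.
Cover the range of $(n_0,n_1)$ by $O(V)$ segments in the corresponding direction.
On each of them $F$ is a quadratic polynomial with leading coefficient $b$.
Put $Y=[MV^{-1}H^{-1/4}]$, and let $\nu$ be the number of points of a segment with
$\|\alpha F\|\le1/(2Y)$. Fej\'er's kernel, Cauchy's inequality and Weyl differencing give
\[
\nu^2\ll\frac{V^2}Y+V+\frac1Y\sum_{i\le Y}\sum_{j\le V}\min\Big(V,\frac1{\|2bij\alpha\|}\Big).
\]
Here $2|b|ij\le N/V$, so \eqref{min} applies with $P=H$. It yields $\nu^2\ll V^2G\LL^9H^{-1/4}$.
The remaining points contribute $O(V^2Y)$ to the sum in \eqref{nondeg}.
Altogether \eqref{nondeg} is $\ll XG^{O(1)}H^{-1/8}\ll X$.

\bigskip

{\it Degenerate families.}
There are $O(V^2|\mathcal E|)$ initial shadows. We fix one, and choose the labels successively,
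allowing only sequences of labels which are realized by some walk.
At step $j$, call a prime {\it old} if it divides $E_0\cdots E_j$, and {\it new} otherwise.
The {\it mass} of the step is the product of $1/p$ over the new primes $p\mid d_j$.
The product of all the masses is the factor $E_0/\Pi$ in \eqref{size}.
Suppose that the labels before step $j$ have been chosen. We distinguish three kinds of choices for $(d_j,d_j^*)$.

(a) {\it Some prime factor of $d_j=p_1\cdots p_J$ is old.}
Let $p_i$ be the largest one. There are at most $J(t+2R)$ possibilities for it.
We have $p_i\nmid E_j$, so \eqref{shift} shows that $m_j\bmod p_i$ is the same for all walks
realizing the earlier labels. The third congruence in \eqref{cong} then determines $n_{j+1}$ modulo $p_i$.
The exceptional edges have been deleted, so $p_i,\dots,p_J$ determine the label.
The primes $p_{i+1},\dots,p_J$ are new, and the sum of $1/p$ over each of the sets
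$\mathcal P_1,\dots,\mathcal P_J$ is at most $1$.
Hence the total mass of these choices is at most $3JR$.

(b) {\it All prime factors of $d_j$ are new, and some prime $p$ divides the denominator of $\delta_j$
but not that of $\delta_{j+1}$.}
The denominator of $\delta_j$ is squarefree and composed of old primes.
So necessarily $p\mid d_j^*$ and $d_j\equiv d_j^*\delta_j\ (p)$.
There are at most $Jt^J$ choices of $d_j^*$ and $p$, and then $O(D/P_1)$ choices of $d_j$,
each of mass at most $1/D$. By \eqref{lac} the total mass is at most $1$.

(c) {\it All other choices.} Their total mass is at most $t^J\sum_{d\in\mathcal D}1/d\le t^J$.

A step of kind (c) increases the number of primes in the denominator of $\delta_j$ by at least $J$.
Any other step decreases it by at most $2J$. In a degenerate family this number is zero at both ends,
so at most $4R/3$ steps are of kind (c). We sum over the positions of these steps and
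use $4JR\le t^J$. The degenerate families contribute
\[
\ll V^2|\mathcal E|\cdot\frac MV\cdot2^{2R}\,(t^J)^{4R/3}\,(4JR)^{2R/3}.
\]
Since $R=t^2$, this proves \eqref{trace}, and with it the Proposition. \hfill$\square$

\bigskip

We now fix $J$ so that the Proposition holds with $A=140$, and we put $c=\sigma/1000$.
We let $B$ be a sufficiently large absolute constant and write $\MM=\MM(\LL^B)$, $\mm=\mm(\LL^B)$.
Let $W$ be the indicator function of the integers having a prime factor in each $I_i$.
Let $\omega_i(v)$ be the number of prime factors of $v$ in $I_i$. We have Ramar\'e's identity
\begin{equation}\label{ramare}
W(j)=\sum_{\substack{j=p_1\cdots p_Jv\\p_i\in I_i}}\ \prod_{i=1}^J\frac1{1+\omega_i(v)},
\end{equation}
unless $p^2\mid j$ for some $p\in\bigcup I_i$. The excluded integers up to $N$ number $N\LL^{-\infty}$.
By Cauchy's inequality they may be ignored in sums with divisor-bounded coefficients.

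\bigskip

{\bf Proof of Theorem \ref{T3}:}
In this proof $k\sim K$ and $(k,l)=1$. Let $\theta_{k,l}$ be the sequence with $\widehat\theta_{k,l}=S_{k,l}$. Put
\[
f_k(n)=\rho(n)\,W\big((n-l)/k\big)\log n\qquad\text{for }l<n\le N,\ n\equiv l\ (k),
\]
and $f_k(n)=0$ otherwise. The theorem follows from the two estimates
\begin{gather}
\sum_k|\widehat f_k(\alpha)|\ll N\LL^{-139},\label{small}\\
\sum_k\|f_k-\theta_{k,l}\|_1\ll N\LL^{-2c},\label{close}
\end{gather}
which we prove in both of its ranges.

In \eqref{small} we remove $\log n$ by partial summation. For $\alpha\in\mm(H)$ we write $n=kj+l$,
insert \eqref{ramare} and apply the Proposition with $u=kv$.
It remains to consider $\alpha\in\MM(H)\setminus\MM$ and $K\le N^{1/2-\varepsilon}$.
By inclusion and exclusion $W(j)=\sum_{s\mid j}\lambda_s$, where $|\lambda_s|\le1$ and $s$ runs over
squarefree integers composed of primes from $\bigcup I_i$. By Rankin's trick the terms with $s>H$
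contribute $N\LL^{-\infty}$. To the others we apply Lemma \ref{L3} with the moduli $ks$.
Each modulus occurs at most $\tau(ks)$ times, and this multiplicity is removed by Cauchy's inequality.

Three kinds of integers $n$ contribute to \eqref{close}. The integers $n\le Z$ give $O((Z+K)\LL)$.
Next come the products $n=p_1p_2$ with $Z<p_1\le p_2$.
At most $\mathcal H(n-l,1)$ values of $k$ divide $n-l$. We fix $p_1$ and apply Lemma \ref{L1} and \eqref{hooley}
to the polynomials $x$ and $p_1x-l$. These products give
\[
\ll N\LL^{o(1)}\sum_{Z<p_1\le\sqrt N}\frac1{p_1}\ll N\LL^{-0.98}.
\]
Finally, there are the primes $n=kj+l>Z$ for which $j$ has no prime factor in some $I_i$.
Lemma \ref{L1} for $x$ and $kx+l$, with Mertens' theorem, shows that they give
$O(N\LL^{o(1)}t^{-\sigma})$. This proves \eqref{close}. \hfill$\square$

\bigskip

{\bf Proof of Theorem \ref{T1}:}
Write $l=l_3$, $\theta_i=\theta_{k_i,l_i}$ and $S_i=S_{k_i,l_i}$.
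By \cite[formula (9)]{Tol-2} (see also \cite[Theorem 3]{Hal}), the integral of
$S_1S_2S_3\,e(-N\alpha)$ over $\MM$ equals the expected main term, with an error whose maximum over
${\bf l}$, summed over all $k_i\le2N^{1/2-\varepsilon}$, is $O(N^2\LL^{-1})$. So we need only consider $\mm$.

Put $U=N/K_3$ and $\eta=\LL^{-24}$. For $k=k_3$ we decompose
$\theta_3=f_k^{(0)}+f_k^{(1)}+f_k^{(2)}$, where
\[
f_k^{(0)}=\theta_3-f_k,\qquad
\widehat f_k^{(1)}=\widehat f_k\,1_{|\widehat f_k|\le\eta U},\qquad
\widehat f_k^{(2)}=\widehat f_k\,1_{|\widehat f_k|>\eta U}.
\]
The function $|\widehat f_k|$ has period $1/k$, so all three sequences are supported on the class $l$ modulo $k$.

For the first two parts we may extend the integral from $\mm$ to the whole circle.
Indeed, let $\alpha=a/q+\beta\in\MM$. The sum of $e(ab/q)$ over the reduced classes $b$ modulo $q$
in a given class modulo $(k_i,q)$ is at most $\tau(q)$ in modulus, by M\"obius inversion.
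So the Bombieri--Vinogradov theorem gives
\[
T_i(\alpha):=\sum_{k_i\sim K_i}\max_{l_i}|S_i(\alpha)|\ll\frac{\tau(q)^2N\log\LL}{q(1+N|\beta|)},
\qquad\int_\MM T_1T_2\,d\alpha\ll N\LL^{o(1)}.
\]
On the other hand, $\sum_k(|\widehat f_k^{(0)}|+|\widehat f_k^{(1)}|)\ll N\LL^{-2c}$ everywhere, by \eqref{close}.

Let $\Gamma=(k_1,k_2,k_3)$. We shall use the fact that $n_1+n_2+n_3=N$ has
\begin{equation}\label{count}
\ll N^2\Gamma/(K_1K_2K_3)
\end{equation}
solutions with $n_i\ll N$ and $n_i\equiv l_i\ (k_i)$. This is because $n_3$ lies in one class modulo
$[k_3,(k_1,k_2)]$, and each $n_3$ occurs in $O(N/[k_1,k_2])$ solutions.

\bigskip

{\it The part $f_k^{(0)}$.}
Lemma \ref{L1} gives $\|\theta_1*\theta_2\|_\infty\ll N\LL^{o(1)}/[k_1,k_2]$.
The sum of $1/[k_1,k_2]$ over the pairs with $(k_1,k_2)\le\LL^5$ is $O(\log\LL)$.
By \eqref{close} these pairs contribute $O(N^2\LL^{-c})$. By \eqref{count} the other pairs contribute
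$\ll N^2\LL^3\sum_{s>\LL^5}\tau(s)s^{-2}\ll N^2\LL^{-1}$.

\bigskip

{\it The part $f_k^{(1)}$.}
Put $\phi(j)=f_k^{(1)}(l+kj)$. Then
\[
\|\phi\|_2^2\ll U\LL^2,\qquad\|\widehat\phi\|_\infty\le\eta U,\qquad
\|\phi\|_\infty\le\LL+\|f_k\|_2^2/(\eta U)\ll\LL^{26}.
\]
In the sum $\Sigma=\sum\theta_1(n_1)\theta_2(n_2)f_k^{(1)}(N-n_1-n_2)$ we replace $n_i$ by $n_i-k_iku_i$,
and we average over $1\le u_i\le[U/K_i]$. Two applications of Cauchy's inequality give
\[
|\Sigma|\le\LL^2\sum_{\substack{1\le n_1,n_2\le5N\\n_i\equiv l_i\,(k_i)}}\mathcal B(N-n_1-n_2).
\]
Here $\mathcal B\ge0$ is supported on the class $l$ modulo $k$, and $\mathcal B(l+kj)^4$ is the average
over $u_1,u_1',u_2,u_2'$ of
\begin{multline*}
\phi(j+k_1u_1+k_2u_2)\,\overline\phi(j+k_1u_1'+k_2u_2)\\
\times\overline\phi(j+k_1u_1+k_2u_2')\,\phi(j+k_1u_1'+k_2u_2').
\end{multline*}
By \eqref{count} and H\"older's inequality,
\begin{equation}\label{box}
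\Sigma\ll\frac{N^2\LL^2}{K_1K_2K_3}\,\Gamma^{3/4}(k_1,k_2)^{1/4}\Big(\frac1U\sum_n\mathcal B(n)^4\Big)^{1/4}.
\end{equation}
This bound is free of $l_1$ and $l_2$. For fixed $k$, the average of $\sum_n\mathcal B(n)^4$ over $k_1,k_2$ equals
\[
\sum_j\phi(j)\sum_{s_1,s_2}w_1(s_1)w_2(s_2)\,\overline\phi(j+s_1)\,\overline\phi(j+s_2)\,\phi(j+s_1+s_2),
\]
where $w_i$ is the probability distribution of $k_i(u_i'-u_i)$.
It is supported on $|s|\le2U$, and it satisfies $w_i(0)\ll N^{-\varepsilon}$ and $w_i(s)\ll\tau(|s|)/U$ for $s\ne0$.
The terms with $s_1s_2=0$ give $O(N^{-\varepsilon}\|\phi\|_4^4)$. By Parseval's identity the others give at most
\[
\eta U\sum_j|\phi(j)|\,\big(A_1(j)A_2(j)\big)^{1/2},\qquad A_i(j)=\sum_{s\ne0}w_i(s)^2|\phi(j+s)|^2 .
\]
Young's inequality shows that $\|A_i\|_2\ll U^{-3/2}\LL^8\|\phi\|_2^2$. So the average is $O(\eta U\LL^{11})$.
The mean value of $\Gamma\cdot(k_1,k_2)^{1/3}$ over the three moduli is $\ll\sum_s\tau(s)s^{-5/3}\ll1$.
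Summing \eqref{box} by H\"older's inequality, we obtain $O(N^2\LL^{-1})$.

\bigskip

{\it The part $f_k^{(2)}$.}
Put $\Psi=\sum_k|\widehat f_k^{(2)}|$. We have to estimate $\int_\mm|S_1S_2|\Psi\,d\alpha$. First,
\[
\Psi(\alpha)\le\frac1{\eta U}\sum_k|\widehat f_k(\alpha)|^2=\sum_{|n|\le N}c_n\,e(\alpha n),
\]
where $c_0\ll K_3\LL^{26}$ and $c_n\ll\tau(|n|)\LL^{26}$ for $n\ne0$. So if $\Phi\ge0$ has period $1/k_i$, then
\[
\int_0^1\Phi\Psi\,d\alpha\ll\LL^{26}\Big(K_3\|\Phi\|_1+\tau(k_i)\LL^2(N/K_i)^{1/2}\|\Phi\|_2\Big).
\]
Let $\xi=\LL^{-66}$. We have $\int_0^1|S_i|^2d\alpha\ll\LL^2N/K_i$ and $K_iK_3\le N^{1-2\varepsilon}$. Hence
\[
\int_0^1|S_i|^2\Psi\,d\alpha\ll\tau(k_i)\LL^{30}\frac{N^2}{K_i^2},\qquad
\int_{|S_i|\le\xi N/K_i}|S_i|^2\Psi\,d\alpha\ll\xi\,\tau(k_i)\LL^{30}\frac{N^2}{K_i^2}.
\]
By Cauchy's inequality, the set on which $|S_i|\le\xi N/K_i$ for $i=1$ or $i=2$ contributes
$O(N^2\LL^{32}\xi^{1/2})=O(N^2\LL^{-1})$ after summation over $k_1,k_2$.
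On the rest of $\mm$ we use \eqref{small}. The integral there is
\[
\ll N\LL^{-139}\,\frac{K_1K_2}{\xi^2N^2}\int_0^1|S_1S_2|^2d\alpha\ll\frac{N^2\LL^{-3}}{[k_1,k_2]},
\]
because $\|\theta_1*\theta_2\|_2^2\le\|\theta_1*\theta_2\|_\infty\|\theta_1\|_1\|\theta_2\|_1$.
The sum of this over $k_1,k_2$ is $O(N^2\LL^{-2})$, and the theorem is proved. \hfill$\square$

\bigskip

{\bf Proof of Theorem \ref{T2}:}
We divide each weight $\tau$ by $\LL$. Then every weight has the form
$h(m)=\kappa\sum_{k\mid m}\psi(k)$, with $(\kappa,\psi)=(4,\chi)$ or $(\LL^{-1},1)$.
Following Hooley's treatment of $\sum r(p-1)$, put
\[
h^\sharp(m)=\kappa\sum_{k\mid m,\ k\le Q}\big(\psi(k)+\psi(m/k)\big).
\]
For $m>Q^2$, the difference $h-h^\sharp$ is $\kappa$ times the sum of $\psi(k)$ over the divisors with
$Q<k<m/Q$. For $Q^2<m\le N$ it is therefore $O(\kappa\LL^{0.01}\mathcal H(m,\psi))$.
Let $\theta=\theta_{1,1}$. We define three sequences on $N/H<n\le N$ by
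\begin{gather*}
F(n)=\theta(n)h(n-1),\qquad F^\sharp(n)=\theta(n)h^\sharp(n-1),\\
\widetilde F(n)=\rho(n)h(n-1)W(n-1)\log n .
\end{gather*}
Their squared $\ell^2$ norms are $O(N\LL^5)$. The omitted integers $n\le N/H$ change the
exponential sums by $N\LL^{-\infty}$, and the sum in the theorem by $N^2\LL^{-\infty}$.

We claim that
\begin{equation}\label{approx}
\|F-\widetilde F\|_1\ll N\LL^{-2c},\qquad\|F-F^\sharp\|_1\ll N\LL^{-0.03}.
\end{equation}
We have $\sum_{n\le N}h(n)/n\ll\LL$, and this bound gains a factor $t^{-\sigma}$ if $n$ is required to
have no prime factor in $I_i$. So the first estimate follows from Lemma \ref{L1} exactly as \eqref{close} did.
For $\psi=1$, the second is immediate from Lemma \ref{L1} and \eqref{hooley}.
For $\psi=\chi$, these give $\sum_{p\le N}\mathcal H(p-1,\chi)^2\ll N\LL^{-1+o(1)}$.
Ford \cite[Theorems 1 and 6]{For} showed that, for $Q^{\nu}\ge2$ and $\nu\le1$, the number of $p\le N$
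such that $p-1$ has a divisor in $(Q,Q^{1+\nu}]$ is $O(N\LL^{-1}\nu^{0.086})$.
In our case $\nu\ll\LL^{-0.99}$, and Cauchy's inequality completes the proof of \eqref{approx}.

Attach the subscript $i$ to the sequences formed with $h_i$.
Lemma \ref{L1}, applied to $x$, $x-1$, $b-x$ and $b-1-x$ with $2<b\le2N$, gives
\[
\|F_1*F_2\|_\infty+\|F_2*\widetilde F_3\|_\infty\ll N\LL^{o(1)},\qquad
\|F_1^\sharp*\widetilde F_3\|_\infty\ll N\LL^{0.01+o(1)}.
\]
Using \eqref{approx}, we replace $F_3$ by $\widetilde F_3$, then $F_1$ by $F_1^\sharp$, and then $F_2$ by $F_2^\sharp$.
We get
\begin{equation}\label{circle}
(F_1*F_2*F_3)(N)=\int_0^1\widehat{F_1^\sharp}\,\widehat{F_2^\sharp}\,\widehat{\widetilde F_3}\,e(-N\alpha)\,d\alpha
+O(N^2\LL^{-c}).
\end{equation}

On $\mm(H)$ the third factor is $O(N\LL^{-139})$. To see this, insert \eqref{ramare} and write
$h(dv)=h(v)\prod_{p\mid d}(1+\psi(p))$ for $d=p_1\cdots p_J$ prime to $v$. Then apply partial summation and
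the Proposition with $l=1$. On $\MM(H)\setminus\MM$ the first factor is $O(N\LL^{-139})$,
by Lemma \ref{L3} with $w=\sqrt N$ and the classes $1$ modulo $k$ and $1\pm k$ modulo $4k$.
By Parseval's identity, we may therefore restrict the integral in \eqref{circle} to $\MM$.

For $a/q+\beta\in\MM$, the Bombieri--Vinogradov theorem gives
\begin{equation}\label{major}
\widehat{F^\sharp}(a/q+\beta)=\gamma^\sharp(a/q)\sum_{n\le N}e(\beta n)+N\LL^{-\infty},
\end{equation}
where $\gamma^\sharp(a/q)$ is the mean of $h^\sharp(x-1)e(ax/q)$ over the reduced classes $x$
to a common period. In the definition of $h^\sharp$ write $k=k'k''$, where $k'\mid(2q)^\infty$ and $(k'',2q)=1$. Then
\[
\gamma^\sharp(a/q)=\sum_{k'\le Q}\mathcal I(k')\cdot\kappa\sum_{k''\le Q/k'}\frac{\psi(k'')}{\varphi(k'')},
\]
where $\mathcal I(k')$ is the mean of $1_{k'\mid x-1}\big(\psi(k')+\psi((x-1)/k')\big)e(ax/q)$.
Each of the two terms of $\mathcal I(k')$ factors over the primes $p\mid2q$.
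If $p^u\,\|\,k'$ and $p^v\,\|\,q$, the local factor is $O(p^{-\max(u,v)})$, and it vanishes unless $u\ge v-2$.
Hence $\sum_{k'}|\mathcal I(k')|\ll\tau(q)^{O(1)}/q$.

The inner sum, with its factor $\kappa$, is $O(\tau(q))$. By a standard elementary evaluation it equals
\[
\varpi\prod_{p\mid2q}\Big(1-\frac{\psi(p)}p\Big)\prod_{p\nmid2q}\Big(1+\frac{\psi(p)}{p(p-1)}\Big)
+O\big((qk')^{1/2}\LL^{-0.99}\big),
\]
where $\varpi=4L(1,\chi)=\pi$ if $\psi=\chi$, and $\varpi=1$ if $\psi=1$.
Write $a/q\equiv\sum_p\alpha_p\pmod1$, where the denominator of $\alpha_p$ is a power of $p$.
Completing the sum over $k'$, we obtain
\[
\gamma^\sharp(a/q)=\gamma(a/q)+O(q\LL^{-0.99}),\qquad
\gamma(a/q)=\varpi\prod_p\int_{\mathbb Z_p}g_{h,p}(x)\,e(\alpha_px)\,dx .
\]
Both $\gamma^\sharp(a/q)$ and $\gamma(a/q)$ are $\ll\tau(q)^{O(1)}/q$.

In particular $\int_\MM|\widehat{F^\sharp}|^2d\alpha\ll N\LL^{o(1)}$.
So \eqref{approx} allows us to replace $\widetilde F_3$ by $F_3^\sharp$ on $\MM$.
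We insert \eqref{major} and integrate over $\beta$.
The terms with $q>\LL^{1/4}$ contribute $O(N^2\LL^{-1/5})$, and in the others we may replace $\gamma^\sharp$ by $\gamma$.
This gives
\[
(F_1*F_2*F_3)(N)=\frac{N^2}2\sum_{q=1}^\infty\sum_{\substack{a\,(q)\\(a,q)=1}}
(\gamma_1\gamma_2\gamma_3)\Big(\frac aq\Big)e\Big(-\frac{aN}q\Big)+O(N^2\LL^{-c}).
\]
The series converges absolutely. By Fourier inversion on each $\mathbb Z_p$ it equals
$\pi^{3-s}\mathfrak S_{\bf h}(N)$. Its local factors are $1+O(p^{-2})$, and they are continuous in $N\in\mathbb Z_p$.

By compactness, it remains only to check that each local factor is positive, where $N$ is odd if $p=2$.
For $p\ge5$, the function $g_{h,p}$ is positive on the $p-2$ classes $x\not\equiv0,1\ (p)$.
By the Cauchy--Davenport theorem, every class is a sum of three of these.
For $p=3$ it is positive on the classes $2\ (3)$ and $10\ (27)$. We take $x_3$ in the first of them and
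arrange any desired value of $x_1+x_2$ modulo $3$.
For $p=2$ it is positive on the classes $3\ (8)$, $5\ (16)$ and $9\ (32)$. We take $x_3$ in the first of them and
arrange any even value of $x_1+x_2$ modulo $8$.
Hence $\mathfrak S_{\bf h}(N)\asymp1$ for odd $N$, and the theorem is proved. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, {\it Oscillations localis\'ees sur les diviseurs},
J. London Math. Soc. 85 (2012), 669--693.

\bibitem{For} K. Ford, {\it The distribution of integers with a divisor in a given interval},
Ann. of Math. 168 (2008), 367--433.

\bibitem{HT} R. R. Hall and G. Tenenbaum, {\it Divisors}, Cambridge Univ. Press, 1988.

\bibitem{Hal} K. Halupczok, {\it On the ternary Goldbach problem with primes in independent arithmetic progressions},
Acta Math. Hungar. 120 (2008), 315--349.

\bibitem{HR} H. A. Helfgott and M. Radziwi{\l}{\l}, {\it Expansion, divisibility and parity}, arXiv:2103.06853.

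\bibitem{Hen} K. Henriot, {\it Nair--Tenenbaum bounds uniform with respect to the discriminant},
Math. Proc. Cambridge Philos. Soc. 152 (2012), 405--424; erratum, 157 (2014), 375--377.

\bibitem{HLWW} G. Hu, G. L\"u, Z. Wang and J. Wu, {\it On the higher-order Titchmarsh divisor problem}, arXiv:2611.12756.

\bibitem{JLL} Y. Jiang, Y.-K. Lau and G. L\"u, {\it An asymptotic formula for primes of the form $u^2+v^2+1$}, arXiv:2611.12467.

\bibitem{Mat} K. Matom\"aki, {\it A Bombieri--Vinogradov type exponential sum result with applications},
J. Number Theory 129 (2009), 2214--2225.

\bibitem{Mik} H. Mikawa, {\it On exponential sums over primes in arithmetic progressions},
Tsukuba J. Math. 24 (2000), 351--360.

\bibitem{OAI-1} OpenAI, {\it Weighted dilation graphs, smooth shifted primes and totient fibers},
preprint, 2026, github.com/openai/math.

\bibitem{OAI-2} OpenAI, {\it The Poisson--Dirichlet law for prime predecessors}, preprint, 2026, github.com/openai/math.

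\bibitem{Pil} C. Pilatte, {\it Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{ST} X. Shao and J. Ter\"av\"ainen, {\it The Bombieri--Vinogradov theorem for nilsequences},
Discrete Analysis (2021), arXiv:2006.05954.

\bibitem{Ter} J. Ter\"av\"ainen, {\it The Goldbach problem for primes that are sums of two squares plus one},
Mathematika 64 (2018), 20--70.

\bibitem{Tol-1} D. I. Tolev, {\it Arithmetic progressions of prime-almost-prime twins}, Acta Arith. 88 (1999), 67--98.

\bibitem{Tol-2} D. I. Tolev, {\it The ternary Goldbach problem with primes from arithmetic progressions}, arXiv:0902.2669.

\bibitem{Tol-3} D. I. Tolev, {\it The ternary Goldbach problem with arithmetic weights attached to two of the variables},
arXiv:0904.3526.

\bibitem{Vau} R. C. Vaughan, {\it The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{Vin} I. M. Vinogradov, {\it Representation of an odd number as the sum of three primes},
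Dokl. Akad. Nauk SSSR 15 (1937), 291--294.

\bibitem{Wal} M. N. Walsh, {\it Shifted convolutions of divisor functions}, arXiv:2610.40439.

\bibitem{Zul} A. Zulauf, {\it \"Uber die Darstellung nat\"urlicher Zahlen als Summen von Primzahlen aus gegebenen
Restklassen und Quadraten mit gegebenen Koeffizienten I}, J. Reine Angew. Math. 192 (1954), 210--229.

\end{thebibliography}
\end{document}
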